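\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PT}[1]{\mathbf{P}_{\!#1}}
\newcommand{\GI}{\mathbf{L}}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}[remark]{Example}

\begin{document}
\title{Half-spaces govern log-concave isoperimetry\\ between exponential and Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a log-concave measure satisfies an isoperimetric inequality with profile $t\log^{1-1/\alpha}(1/t)$, $1\le\alpha<2$, as soon as half-spaces do, with a constant that does not depend on the dimension. For an arbitrary log-concave measure, we show that linear functions control the $p$-th moments of all Lipschitz functions up to a factor $C\sqrt{\log p}$.
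\end{abstract}

\section{Introduction}

This paper proves dimension free isoperimetric inequalities for log-concave measures that have no product structure and no symmetry. Throughout, $\mu$ is a probability measure with a log-concave density on the Euclidean space $\R^n$. For a Borel set $A$, let $A_\rho$ be the set of points within distance $\rho$ of $A$. The boundary measure of $A$ and the isoperimetric profile of $\mu$ are
$$
\mu_s(\partial A)=\liminf_{\rho\to0^+}\frac{\mu(A_\rho\setminus A)}{\rho},
\qquad I_\mu(t)=\inf\{\mu_s(\partial A);\ \mu(A)=t\}.
$$
We write $J_\mu(t)$ for the same infimum taken over half-spaces only. For the products $\mu^m$ we set $I_{\mu^\infty}=\inf_mI_{\mu^m}$ and $J_{\mu^\infty}=\inf_mJ_{\mu^m}$. These functions are symmetric about $1/2$, so we only consider $t\le1/2$. The letters $c,C$ denote positive universal constants, which may change from line to line.

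For the Gaussian measure $I_\mu=J_\mu$, by the theorem of Sudakov--Tsirel'son and Borell, and the profile has order $t\sqrt{\log(1/t)}$. For products of the exponential law it has order $t$, by Bobkov and Houdr\'e \cite{BH}. Barthe, Cattiaux and Roberto \cite{BCR0,BCR} filled the range between these two cases. If $\mu$ has density proportional to $e^{-\Phi(|x|)}$ on the line, with $\Phi$ convex and $\sqrt\Phi$ concave, they showed that half-spaces are approximate solutions of the isoperimetric problem for all the products $\mu^m$. The resulting profiles have the form $t\,h(\log\frac1t)$, where
\begin{equation}\label{eq:h}
h(q)\ \text{is non-decreasing and}\ h(q)/\sqrt q\ \text{is non-increasing.}
\end{equation}
E.~Milman \cite{M09} extended this tensorization theorem. Related results are known for $\ell_p$ balls \cite{So} and for radial measures \cite{Hu}.

One would like to know whether half-spaces owe this role to the product structure, or only to convexity. At the two ends of the range the answer was found recently. At the exponential end it is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}, which is now a theorem; see Bizeul, Klartag and Lehec \cite{BKL} and Balasubramanian and Kasiviswanathan \cite{BK}. It states that
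\begin{equation}\label{eq:KLS}
\var_\mu(f)\le C\,\|\mathrm{Cov}(\mu)\|_{\rm op}\int|\nabla f|^2d\mu
\end{equation}
for every log-concave $\mu$ and every locally Lipschitz $f$. At the Gaussian end it is Bizeul's conjecture \cite{Biz} that subgaussian marginals imply a logarithmic Sobolev inequality, which is proved in \cite{OAI}. The intermediate question, for marginals with tails $e^{-|x|^\alpha}$, was also raised in \cite{Biz} and answered there up to a factor $n^{1-1/\alpha}$. All these statements are consequences of the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}. To our knowledge, no dimension free result for general log-concave measures was available between the two ends.

We settle the intermediate question. For $1\le\alpha<2$ and every log-concave $\mu$,
\begin{equation}\label{eq:intro1}
J_\mu(t)\ge t\log^{1-\frac1\alpha}\frac1t\quad(\forall t)
\quad\Longrightarrow\quad
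I_{\mu^\infty}(t)\ge c\sqrt{2-\alpha}\;t\log^{1-\frac1\alpha}\frac1t\quad(\forall t).
\end{equation}
Likewise, the $\psi_\alpha$ norms of Lipschitz functions are controlled by those of linear functions. Together with \cite{OAI} this covers every $\alpha\in[1,2]$. Theorem~\ref{th:iso} treats all the functions $h$ in \eqref{eq:h}. We also obtain two statements that assume nothing about the tails. For every log-concave $\mu$,
\begin{equation}\label{eq:intro2}
J_{\mu^\infty}(t)\ \ge\ I_{\mu^\infty}(t)\ \ge\ \frac{c\,J_{\mu^\infty}(t)}{\sqrt{\log(2+\log(1/t))}},
\end{equation}
and for every $1$-Lipschitz $f$ and every $p\ge2$,
\begin{equation}\label{eq:intro3}
\Big\|f-\int f\,d\mu\Big\|_{L^p(\mu)}\le C\sqrt{\log p}\;\sigma_p(\mu).
\end{equation}
Here $\sigma_p(\mu)$ is the supremum of the left-hand side over $1$-Lipschitz linear functions. The conjecture of \cite{LW} predicts \eqref{eq:intro2} and \eqref{eq:intro3} without the logarithmic factors. We have not been able to remove them, and our method is limited to Euclidean enlargements.

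The proof uses \eqref{eq:KLS} only as a statement, and it does not use \cite{OAI}. We take a function that is nearly extremal in an infimum convolution inequality, and compose it with the random contractions generated by the Langevin diffusion. The contraction improves the function, while the mean of its gradient causes a loss. Section~\ref{S2} shows that the gain exceeds the loss, up to a very small linear functional. The time needed by the flow depends on the dimension, so this functional could still accumulate. Section~\ref{S3} shows that it does not. The consequences are drawn in Sections~\ref{S4}--\ref{S6}.

Several ideas come from earlier work. The flow is a continuous time version of the iteration of the gradient, with an account of the means lost at each step, which underlies the proofs of \eqref{eq:KLS}; as far as we know, that scheme goes back to Song and Zhang. A related iteration is applied to an extremal function in \cite{OAI}. The conditional laws of Section~\ref{S2} are those of Eldan's stochastic localization \cite{El}, in the form used by Klartag and Putterman \cite{KP}. For infimum convolutions in this context we refer to \cite{BGL,LW}.

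\section{A sufficient condition for a gradient to have small mean}\label{S2}

This section bounds the mean of a vector field in terms of the convexity of the potential along that field.

Assume that $\mu$ is centered, and let $\Lambda(\theta)=\log\int e^{\la\theta,x\ra}d\mu(x)$. Let $(Y_t)_{t\ge0}$ be a standard Brownian motion with initial law $\mu$, and let $\mu_t=e^{-V_t}dy$ be the law of $Y_t$. The conditional law $\pi$ of $Y_0$ given $Y_t=y$ has a $t^{-1}$-uniformly convex potential. So it satisfies the Brascamp--Lieb inequality $\var_\pi(\psi)\le t\int|\nabla\psi|^2d\pi$. By differentiation, $\nabla^2V_t(y)=t^{-1}\mathrm{Id}-t^{-2}\mathrm{Cov}(\pi)$, and for $k\ge3$ the tensor $-t^k\nabla^kV_t(y)$ is the $k$-th cumulant of $\pi$. Hence $0\le\nabla^2V_t\le t^{-1}\mathrm{Id}$. For $t\in[\frac12,1]$, the third and fourth derivatives of $V_t$, evaluated on unit vectors, are bounded by $C$. Set
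$$
b_t(y,w)=V_t(y+w)-V_t(y)-\la\nabla V_t(y),w\ra .
$$
This function is convex in $w$, and $0\le b_t(y,w)\le|w|^2/(2t)$. For a vector field $w$ we put $\cB_t(w)=\int b_t(y,w(y))\,d\mu_t(y)$.

Let $D\ge1$ and $0<\eta\le1/D$. We say that $\mu$ satisfies $H(D,\eta)$ if there are an integer $j\ge1$ with $4^{-j}\le\eta^{44}$ and numbers $t_1,\dots,t_j>0$ such that
\begin{equation}\label{eq:H}
\sum_{k=1}^jt_k\le c_0,\qquad
\Lambda(\theta)\le\frac{t_k}{2}|\theta|^2\quad\text{whenever }|\theta|\le\frac{4^{-k}D}{t_k}.
\end{equation}
Here $c_0\le1/4$ is a small universal constant, fixed in Lemma~\ref{lem:decay}. Condition \eqref{eq:H} gives $\mathrm{Cov}(\mu)\le t_k\mathrm{Id}$. By \eqref{eq:KLS} and tensorization, the Poincar\'e constant of $\mu_{t_k}$ is at most $Ct_k$. That of $\mu_1$ is at most $2$ if $c_0$ is small.

\begin{proposition}\label{prop:ell}
Assume $H(D,\eta)$. There is a linear map $\ell:L^2(\mu_1)\to\R^n$ such that
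\begin{equation}\label{eq:ell1}
|\ell(F)|^2\le C\eta^2\,\var_{\mu_1}(F)
\end{equation}
for all $F$, and such that every $D$-Lipschitz function $F$ satisfies
\begin{equation}\label{eq:ell2}
\Big|\int\nabla F\,d\mu_1-\ell(F)\Big|^2\le C\,\cB_1(\nabla F).
\end{equation}
\end{proposition}

\begin{proof}
The argument relies on the three lemmas that follow it. Write $Y=Y_{1/2}$ and $H=\nabla^2V_{1/2}(Y)$. Let $w$ be a bounded field. Apply Lemma~\ref{lem:decay} with $r=1/2$ to $\varepsilon w$ and let $\varepsilon\to0$. This gives
$$
|\E w(Y)|^2\le C\,\E\la(H+\eta^2)w(Y),w(Y)\ra .
$$
For a unit vector $e$, choose $w(Y)=z:=(H+\eta^2)^{-1}e$. We get $\E\la z,e\ra\le C$, and therefore
$$
\E\la Hz,z\ra\le C,\qquad \E|\eta^2z|^2\le C\eta^2 .
$$
Also $|z|\le\eta^{-2}$ and $|Hz|\le1$. For Lipschitz $F$ define
$$
\ell(F)=\eta^2\,\E\big[(H+\eta^2)^{-1}\nabla F(Y_1)\big].
$$
By the Cauchy--Schwarz inequality,
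\begin{equation}\label{eq:ell3}
|\ell(F)|^2\le C\eta^2\,\E\big|\E[\nabla F(Y_1)\,|\,Y]\big|^2 .
\end{equation}
Gaussian integration by parts gives $|\E[\nabla F(Y_1)|Y]|^2\le2\var(F(Y_1)|Y)$. This proves \eqref{eq:ell1}, and $\ell$ extends to $L^2(\mu_1)$.

Now let $F$ be $D$-Lipschitz, and set $w=\nabla F(Y_1)$ and $\cB=\cB_1(\nabla F)$. If $\cB\ge\eta^{42}$, Lemma~\ref{lem:decay} with $r=1$ gives $\E|\E[w|Y]|^2\le C\cB$. In view of \eqref{eq:ell3}, both $|\E w|^2$ and $|\ell(F)|^2$ are then at most $C\cB$.

Suppose that $\cB<\eta^{42}$. Let $\xi$ minimize $b_{1/2}(Y,\xi)+|w-\xi|^2$. The map $w\mapsto\xi$ is a proximal map fixing $0$, so $|\xi|\le D$. Lemma~\ref{lem:lift} gives $\E b_{1/2}(Y,\xi)+\E|w-\xi|^2\le\cB$. Since $e-\eta^2z=Hz$,
$$
\la\E w-\ell(F),e\ra=\E\la Hz,w\ra\le\E\la Hz,\xi\ra+\sqrt\cB .
$$
Apply Lemma~\ref{lem:taylor} with $M=\eta^{-2}$. As $DM^3\cB^{1/6}\le1$, the right-hand side is at most $C\sqrt\cB$.
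\end{proof}

\begin{lemma}\label{lem:lift}
For $0<s<t$ and $y,w\in\R^n$,
$$
b_t(y,w)\ge\E\Big[\inf_\xi\Big\{b_s(Y_s,\xi)+\frac{|w-\xi|^2}{2(t-s)}\Big\}\,\Big|\,Y_t=y\Big].
$$
\end{lemma}

\begin{proof}
We use the transport argument of \cite{CE}. Given $Y_t=y$, the density of $Y_s$ is $e^{-U}$, where
$$
U(x)=V_s(x)+\frac{|y-x|^2}{2(t-s)}-V_t(y).
$$
Define $\tilde U$ in the same way with $y+w$ in place of $y$. Let $x\mapsto x+\xi(x)$ be the Brenier map from $e^{-U}$ to $e^{-\tilde U}$. It is smooth and Lipschitz by Caffarelli's theorems. The change of variables formula gives
$$
\tilde U(x+\xi)-U(x)=\log\det(\mathrm{Id}+\nabla\xi)\le\mathrm{div}\,\xi .
$$
After an integration by parts, $\tilde U(x+\xi)-U(x)-\la\nabla U(x),\xi\ra$ has a non-positive mean under $e^{-U}$. This expression equals
$$
b_s(x,\xi)+\frac{|w-\xi|^2}{2(t-s)}+\frac{\la y-x,w\ra}{t-s}-V_t(y+w)+V_t(y),
$$
and the mean of $(y-x)/(t-s)$ is $\nabla V_t(y)$.
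\end{proof}

\begin{lemma}\label{lem:decay}
Assume $H(D,\eta)$. Let $r\in\{\frac12,1\}$ and let $w$ be a field with $|w|\le D$. Then
$$
\E\big|\E[w(Y_r)\,|\,Y_{r/2}]\big|^2\le C\big(\cB_r(w)+\eta^{44}\,\E|w(Y_r)|^2\big).
$$
\end{lemma}

\begin{proof}
Let $\cB$ be the quantity in parentheses. For $t<r$ set $w_t(y)=\E[w(Y_r)|Y_t=y]$ and $N(t)=\E|w_t(Y_t)|^2$. By It\^o's formula $N'(t)=\E|\nabla w_t(Y_t)|^2$, with the Hilbert--Schmidt norm. Put
$$
\hat b_t(y,w)=\inf_\xi\Big\{b_t(y,\xi)+\frac{|w-\xi|^2}{2(r-t)}\Big\},\qquad\hat b_r=b_r .
$$
These functions are convex in $w$. For $s\le t\le r$, Lemma~\ref{lem:lift} gives $\hat b_t(y,w)\ge\E[\hat b_s(Y_s,w)|Y_t=y]$. Using this twice, with Jensen's inequality in between, we get
$$
\E\hat b_s(Y_s,w_t(Y_t))\le\E\hat b_t(Y_t,w_t(Y_t))\le\E\hat b_t(Y_t,w(Y_r))\le\cB .
$$

Fix $k\le j$ and $t\in[r/2,r)$, and take $s=t_k$, $\varepsilon=4^{-k}$. By the last display there is a random vector $\xi$ with
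$$
\E b_s(Y_s,\xi)\le\cB,\qquad\E|w_t(Y_t)-\xi|^2\le2\cB .
$$
Let $\bar w=\E[w_t(Y_t)\,|\,Y_t-Y_s]$. It is independent of $Y_s$, and the Poincar\'e inequality for $\mu_s$ gives
$$
\E|w_t(Y_t)-\bar w|^2\le CsN'(t).
$$
For a fixed vector $z$, the number $\E b_s(Y_s,z)$ is the relative entropy of the law of $Y_s+z$ with respect to $\mu_s$. Hence it is at least $\la\theta,z\ra-\Lambda(\theta)-s|\theta|^2/2$ for every $\theta$. If $|z|\le\varepsilon D$, the choice $\theta=z/(2s)$ and \eqref{eq:H} give $\E b_s(Y_s,z)\ge|z|^2/(4s)$. By the convexity of $b_s$ and its quadratic upper bound,
$$
\frac{\varepsilon^2}{4s}\,\E|\bar w|^2\le\E b_s(Y_s,\varepsilon\bar w)
\le\varepsilon\,\E b_s(Y_s,\xi)+\frac{\varepsilon^2}{s}\,\E|\bar w-\xi|^2 .
$$
Since $N(t)=\E|\bar w|^2+\E|w_t(Y_t)-\bar w|^2$, there is a universal $C_1\ge1$ such that
$$
N(t)\le C_1\big(4^k\cB+t_kN'(t)\big),\qquad 1\le k\le j,\quad r/2\le t<r .
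$$

So $(\log N)'\ge1/(2C_1t_k)$ wherever $N\ge2C_14^k\cB$. The non-decreasing function $N$ therefore stays in $[2C_14^k\cB,\,2C_14^{k+1}\cB]$ for a time at most $3C_1t_k$. Moreover $N\le\E|w(Y_r)|^2\le4^j\cB$. If $c_0<1/(12C_1)$, these times add up to less than $r/2$. Hence $N(r/2)\le8C_1\cB$.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $r\in\{\frac12,1\}$ and $H=\nabla^2V_r(Y_r)$. Let $\xi,z$ be random vectors with $|\xi|\le D$ and $|z|\le M$, where $D,M\ge1$. If $\E b_r(Y_r,\xi)\le\cB$, then
$$
|\E\la Hz,\xi\ra|\le\sqrt\cB\,\Big(1+\E\la Hz,z\ra+CDM^3\big(\cB^{1/6}+\cB^{1/2}\big)\Big).
$$
\end{lemma}

\begin{proof}
We first argue at a fixed point $y$, writing $V=V_r$ and $b=b_r(y,\xi)$. We claim that
\begin{equation}\label{eq:flat}
\la H\xi,\xi\ra\le CD^2b^{1/3},\qquad
|\nabla^3V(y)[\xi,z,z]|\le C|z|^2\la H\xi,\xi\ra^{1/2}.
\end{equation}
The first bound is clear if $|\xi|\le b^{1/3}$. Otherwise let $e=\xi/|\xi|$. For $0<s\le|\xi|$ we have $b\ge b_r(y,se)\ge\frac{s^2}2\la He,e\ra-Cs^3$, and we let $s$ tend to $b^{1/3}$.

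For the second bound, let $\pi$ be the law of $Y_0$ given $Y_r=y$, with barycenter $a$. The quadratic form $Q(\psi)=r\int|\nabla\psi|^2d\pi-\var_\pi(\psi)$ is non-negative. For $\psi_1=\la\xi,\cdot\ra$ and $\psi_2=\la z,\cdot-a\ra^2$ one has
$$
Q(\psi_1)=r^2\la H\xi,\xi\ra,\qquad Q(\psi_2)\le4r^2|z|^4,\qquad Q(\psi_1,\psi_2)=r^3\nabla^3V(y)[\xi,z,z].
$$
The Cauchy--Schwarz inequality for $Q$ completes the proof of \eqref{eq:flat}.

By convexity, $b\ge\la\nabla V(y+sz)-\nabla V(y),\xi-sz\ra$ for all $s>0$. Taylor's formula and \eqref{eq:flat} give
$$
s\la Hz,\xi\ra\le b+s^2\la Hz,z\ra+Cs^2M^2Db^{1/6}+Cs^3M^3D .
$$
Take expectations, divide by $s$ and let $s$ tend to $\sqrt\cB$. The same argument applies to $-z$.
\end{proof}

\section{An infimum convolution inequality}\label{S3}

Here we combine Proposition~\ref{prop:ell} with the Langevin flow. We write $\nu=\mu_1$, $V=V_1$ and $b=b_1$. We assume for the moment that $\nabla^2V\ge\kappa\,\mathrm{Id}$ for some $\kappa>0$. None of the final constants will depend on $\kappa$. Let $(\PT t)$ be the semigroup generated by $\GI=\Delta-\nabla V\cdot\nabla$.

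Consider the stationary solution of $dx_s=-\nabla V(x_s)\,ds+\sqrt2\,dB_s$ for $s\le0$. We read time backwards, and set $X_t=x_{-t}$ and $W_t=B_0-B_{-t}$ for $t\ge0$. Let $(\cF_t)$ be the filtration of the Brownian motion $W$, and write $\E_t=\E[\,\cdot\,|\cF_t]$. Stopping times always refer to this filtration. For $u\le t$, let $\Phi_{t,u}$ be the flow of the equation from time $-t$ to time $-u$. It is defined pathwise, and $X_u=\Phi_{t,u}(X_t)$. We need the following standard facts.
\begin{enumerate}
\item[(a)] The map $\Phi_{t,u}$ is $e^{-\kappa(t-u)}$-Lipschitz and depends only on the increments of $W$ on $[u,t]$. Moreover $\E[F\circ\Phi_{t,u}]=\PT{t-u}F$.
\item[(b)] The process $(X_{t+u})_{u\ge0}$ is independent of $\cF_t$. For a bounded stopping time $\tau$, the vector $X_\tau$ has law $\nu$ and is independent of $\cF_\tau$. By reversibility, $(X_t)$ is a diffusion with generator $\GI$ in its own filtration, which contains $(\cF_t)$.
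\item[(c)] If $F$ is Lipschitz, or the exponential of a Lipschitz function, the Clark--Ocone formula reads
$$
\int F\circ\Phi_{t,0}\,d\nu=\int F\,d\nu+\sqrt2\int_0^t\Big\la\int\nabla(F\circ\Phi_{u,0})\,d\nu,\ dW_u\Big\ra .
$$
\end{enumerate}
For $0<\lambda\le1$ and a $\lambda D$-Lipschitz function $f$, set
$$
f^\sharp(x)=\max_y\Big\{f(y)-\frac\lambda2|x-y|^2\Big\}.
$$
This function is $\lambda D$-Lipschitz, and $f\le f^\sharp\le f+\lambda D^2/2$. Where $f^\sharp$ is differentiable, the maximum is attained at $y=x+\nabla f^\sharp(x)/\lambda$.

\begin{theorem}\label{th:ic}
There are universal constants $\lambda,c_1\in(0,1)$ with the following property. Assume that $\mu$ satisfies $H(D,\eta)$ with $\eta^{1/2}D^6\le c_1$, and that $V$ is uniformly convex. Then every $\lambda D$-Lipschitz function $f$ satisfies
$$
\log\int e^fd\nu\le1+\int f^\sharp d\nu .
$$
\end{theorem}

\begin{proof}
Let $\mathcal V$ be the supremum of $\log\int e^fd\nu-\int f^\sharp d\nu$ over $\lambda D$-Lipschitz functions. By the Bakry--\'Emery criterion and Herbst's argument, this difference is at most $\|f\|_{\rm Lip}^2/(2\kappa)$. In particular $\mathcal V$ is finite. Suppose that $\mathcal V>1$, and fix a function $f$ for which the difference is at least $\mathcal V-1/10$. Define
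$$
f_t=f\circ\Phi_{t,0},\qquad g_t=f_t^\sharp,\qquad G_t=g_t(X_t),
$$
$$
m_t=\int g_t\,d\nu,\qquad a_t=\int\nabla g_t\,d\nu,\qquad\cB_t=\int b(x,\nabla g_t(x)/\lambda)\,d\nu(x).
$$
From now on $\cB_t$ has this meaning. Since $f_t$ is $\lambda D$-Lipschitz, the continuous process
$$
\Delta_t=\mathcal V-\log\int e^{f_t}d\nu+m_t
$$
is non-negative, and $\Delta_0\le1/10$. By (a), $\Delta_t\ge\mathcal V-D^2e^{-2\kappa t}/(2\kappa)$. So the first time $\tau$ at which $\Delta_t=1$ is a bounded stopping time. Put
$$
\cG=\E[G_0-G_\tau],\qquad
\Theta(s)=\Big(\E\int_0^\tau|\ell(\PT sg_t)|^2dt\Big)^{1/2},
$$
where $\ell$ comes from Proposition~\ref{prop:ell}. These quantities are studied in the lemmas below, whose constants do not depend on $\lambda$.

By (c), $d\log\int e^{f_t}d\nu=\sqrt2\la z_t,dW_t\ra-|z_t|^2dt$ for a bounded process $z_t$. Together with Lemma~\ref{lem:mono} this gives
$$
d\Delta_t=\sqrt2\la a_t-z_t,dW_t\ra+|z_t|^2dt-dA_t ,
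$$
where $A$ is non-decreasing and $\E A_\tau=\cG$. For $t\le\tau$, the finite variation part of $d(1-e^{-2\Delta_t})$ is
$$
2e^{-2\Delta_t}\big((|z_t|^2-2|a_t-z_t|^2)\,dt-dA_t\big)\le4|a_t|^2dt-2e^{-2}dA_t .
$$
Taking expectations at time $\tau$, we obtain
\begin{equation}\label{eq:balance}
1-e^{-2}+2e^{-2}\cG\le\frac15+4\,\E\int_0^\tau|a_t|^2dt .
\end{equation}

On the other hand, \eqref{eq:ell2} applied to $g_t/\lambda$ gives
\begin{equation}\label{eq:al}
|a_t-\ell(g_t)|^2\le C\lambda^2\cB_t ,
\end{equation}
and $\lambda\E\int_0^\tau\cB_t\,dt\le\cG$ by Lemma~\ref{lem:mono}. Lemmas~\ref{lem:fast} and~\ref{lem:slow} together give $\Theta(0)\le C\sqrt{\lambda\cG}+C\eta^{1/4}D^3$. Therefore
$$
\E\int_0^\tau|a_t|^2dt\le C\lambda\cG+C\eta^{1/2}D^6 .
$$
If $\lambda$ and $c_1$ are small enough, this contradicts \eqref{eq:balance}.
\end{proof}

We keep the notation of this proof for the rest of the section. Since $\nu$ has Poincar\'e constant at most $2$, inequality \eqref{eq:ell1} implies
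\begin{equation}\label{eq:ellP}
|\ell(\PT sF)|\le C\eta e^{-s/2}\|F\|_{L^2(\nu)},\qquad|\ell(\PT sg_t)|\le C\eta De^{-s/2}.
\end{equation}

\begin{lemma}\label{lem:mono}
The process $G$ is continuous and non-increasing, and its total decrease is at most $D^2$. For every bounded stopping time $\tau'\ge t$,
$$
\lambda\,\E_t\int_t^{\tau'}\cB_u\,du\le\E_t[G_t-G_{\tau'}].
$$
Moreover $m_t=m_0+\sqrt2\int_0^t\la a_u,dW_u\ra-A_t$, where $A$ is continuous and non-decreasing, and $\E A_\tau=\cG$.
\end{lemma}

\begin{proof}
Continuity is clear. Since $f_t(X_t)=f(X_0)$, we have $0\le G_t-f(X_0)\le D^2$. Let $y$ be a maximizer in the definition of $g_t(X_t)$. For $u\le t$ put
$$
\xi_u=\Phi_{t,u}(y)-X_u,\qquad\gamma_u=\nabla V(X_u+\xi_u)-\nabla V(X_u).
$$
Then $\frac d{du}\xi_u=\gamma_u$ and $G_u\ge f_t(y)-\frac\lambda2|\xi_u|^2$. Hence
\begin{equation}\label{eq:gain}
G_u-G_t\ge\frac\lambda2\big(|\xi_t|^2-|\xi_u|^2\big)=\lambda\int_u^t\la\gamma_s,\xi_s\ra\,ds\ge0 .
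\end{equation}
Letting $u$ increase to $t$, we find that for almost every $t$,
$$
-G_t'\ge\lambda\la\gamma_t,\xi_t\ra\ge\lambda\,b(X_t,\nabla g_t(X_t)/\lambda).
$$
The inequality of the lemma follows by integration and (b).

The argument for \eqref{eq:gain} applies to any starting point, so $g_t\le g_u\circ\Phi_{t,u}$. Integrate this against $\nu$ and use (c) on each interval $[u_i,u_{i+1}]$ of a partition. The increments of $m$ are then bounded above by the stochastic integral of
$$
\sqrt2\int\nabla(g_{u_i}\circ\Phi_{u,u_i})\,d\nu=\sqrt2\int(g_{u_i}\circ\Phi_{u,u_i})\nabla V\,d\nu .
$$
This integrand is bounded, and it tends to $\sqrt2\,a_u$ as the mesh tends to zero. So $A$ is non-decreasing. Finally $\E m_\tau=\E G_\tau$ by (b).
\end{proof}

Given $S>0$, we write $\delta_t=G_t-G_{t+S}$ and $F_{t,u}=g_t\circ\Phi_{t+u,t}$. By Lemma~\ref{lem:mono} and (b), for $0\le u\le S$,
\begin{equation}\label{eq:delta}
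0\le\delta_t\le D^2,\qquad\int_0^\infty\delta_t\,dt\le SD^2,\qquad
\E_t\|F_{t,u}-g_{t+u}\|_{L^2(\nu)}^2\le D^2\,\E_t\delta_t .
\end{equation}
The next lemma says that when $G$ decreases little, the noise acts on $g_t$ essentially through its total increment.

\begin{lemma}\label{lem:exch}
Let $\hat F_t=\E[F_{t,S}\,|\,\cF_t,\ W_{t+S}-W_t]$. Then
$$
\E\|F_{t,S}-\hat F_t\|_{L^2(\nu)}^2\le C(1+S)^2D^2\,\E\delta_t .
$$
\end{lemma}

\begin{proof}
Condition on $\cF_t$ and on $X_{t+S}$. Then $G_t=F_{t,S}(X_{t+S})$ is a function of the noise on an interval of length $S$. We parametrize this interval by $s\in[0,S]$, in the forward direction. Let $x_s$ be the trajectory started from $X_{t+S}$, and let $y_s$ be the one started from a maximizer for $g_{t+S}(X_{t+S})$. Put $\xi_s=y_s-x_s$ and $\gamma_s=\nabla V(y_s)-\nabla V(x_s)$. Since $0\le\nabla^2V\le\mathrm{Id}$, we have $|\gamma_s|^2\le\la\gamma_s,\xi_s\ra$. So \eqref{eq:gain} gives
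$$
|\xi_s-\xi_0|^2\le S\delta_t/\lambda .
$$
Now add to the noise a drift $\chi$ with $\int_0^S\chi=0$. Let $x'_s$ be the new trajectory from $X_{t+S}$, and keep $y_s$ unchanged. By the convexity of $V$, $|x'_s-x_s|\le\|\chi\|_1$, and
$$
\frac d{ds}\frac{|y_s-x'_s|^2}2\le-\la y_s-x'_s,\chi_s\ra\le-\la\xi_s,\chi_s\ra+\|\chi\|_1|\chi_s| .
$$
Since $g_t(x'_S)\ge f_t(y_S)-\frac\lambda2|y_S-x'_S|^2$ and $f_t(y_S)-\frac\lambda2|\xi_0|^2=G_t-\delta_t$, we get
\begin{align*}
g_t(x'_S)&\ge G_t-\delta_t+\lambda\int_0^S\la\xi_s-\xi_0,\chi_s\ra\,ds-\lambda\|\chi\|_1^2\\
&\ge G_t-2\delta_t-(S^2+S)\|\chi\|_2^2 .
\end{align*}

Expand the white noise in an orthonormal basis of $L^2[0,S]$ whose first element is constant. The coefficients $\omega_0,\omega_1,\dots$ are independent standard Gaussian vectors, and $\omega_0$ is a multiple of $W_{t+S}-W_t$. Regard $G_t$ as a Lipschitz function $\Psi$ of $\omega=(\omega_1,\dots,\omega_N)$, with the other coefficients fixed. We have shown that
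$$
\Psi(\omega+v)\ge\Psi(\omega)-2\delta_t(\omega)-K|v|^2,\qquad K=2(S^2+S).
$$
Let $\tilde\Psi(\omega)=\min_v\{\Psi(\omega+v)+2K|v|^2\}$. Then $0\le\Psi-\tilde\Psi\le2\delta_t$. Any minimizer satisfies $K|v|^2\le2\delta_t$, so $|\nabla\tilde\Psi|^2\le32K\delta_t$ almost everywhere. The Gaussian Poincar\'e inequality bounds the variance of $\Psi$ by the mean of $64K\delta_t+8\delta_t^2$. Take expectations and let $N\to\infty$. The reverse martingale theorem and Kolmogorov's zero-one law give the result.
\end{proof}

\begin{lemma}\label{lem:fast}
$\Theta(8)\le\frac12\Theta(0)+C\eta D^2$.
\end{lemma}

\begin{proof}
We show that $\Theta$ is almost log-convex, so that its eventual exponential decay must begin at once. Fix $s\ge0$ and $S>0$. Conditionally on $\cF_t$, the vector $\ell(\PT s\hat F_t)$ is a function of $W_{t+S}-W_t$. Expand it in Hermite polynomials. Since $\{t<\tau\}\in\cF_t$, there are numbers $\beta_i\ge0$ such that for $0\le u\le S$,
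$$
\varphi(u)^2:=\E\int_0^\tau\big|\E_{t+S-u}\,\ell(\PT s\hat F_t)\big|^2dt=\sum_{i\ge0}\beta_i\Big(1-\frac uS\Big)^i .
$$
By (a), $\E_{t+S-u}F_{t,S}=\PT uF_{t,S-u}$. We make three changes in the definition of $\varphi(u)$. We replace $\hat F_t$ by $F_{t,S}$, then $F_{t,S-u}$ by $g_{t+S-u}$, and then the interval $[S-u,\tau+S-u]$ by $[0,\tau]$. The result is $\Theta(s+u)$. The errors are controlled by Lemma~\ref{lem:exch}, \eqref{eq:delta} and \eqref{eq:ellP}, which give
\begin{equation}\label{eq:approx}
|\varphi(u)-\Theta(s+u)|\le C\eta D^2(1+S)^{3/2}e^{-s/2}.
\end{equation}

For $k\ge0$ set $d_k=4(k+2)/(k+1)$, and let $s_0=0$, $s_{k+1}=s_k+d_k$. Choose $s=s_k$ and $S=(k+2)^2d_k$. Then $1-(d_k+d_{k+1})/S=(1-d_k/S)^2$. By the Cauchy--Schwarz inequality $\varphi(d_k)^2\le\varphi(0)\varphi(d_k+d_{k+1})$, and hence
$$
2\varphi(d_k)\le\tfrac12\varphi(0)+2\varphi(d_k+d_{k+1}).
$$
Put $x_k=2^k\Theta(s_k)$. Since $s_k\ge4k$, inequality \eqref{eq:approx} gives
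$$
x_{k+1}-x_k\le x_{k+2}-x_{k+1}+C\eta D^2(k+2)^3\,2^ke^{-2k}.
$$
Moreover $x_k\to0$, by \eqref{eq:ellP} and because $\tau$ is bounded. Summing over $k$ yields $x_1-x_0\le C\eta D^2$. This is the claim, as $s_1=8$.
\end{proof}

\begin{lemma}\label{lem:slow}
$\Theta(0)\le\Theta(8)+C\sqrt{\lambda\cG}+C\eta^{1/4}D^3$.
\end{lemma}

\begin{proof}
Take $S=8$. Fix $t$, work on the event $\{t<\tau\}$, and set
$$
\tau'=\min(\tau,t+8),\qquad\Gamma_t=\E_t[G_t-G_{\tau'}],\qquad\pi_t=\PP(\tau\le t+8\,|\,\cF_t).
$$
Note that $\E\int_0^\tau\Gamma_t\,dt\le8\cG\le8D^2$ and $\E\int_0^\tau\pi_t\,dt\le8$.

We first show that $a$ has a small drift. Let $e$ be a unit vector and $\phi=\la\nabla V,e\ra$, so that $\la a_u,e\ra=\int\phi\,g_u\,d\nu$. Apply It\^o's product rule to $\phi(X_u)G_u$ in the filtration of $X$. Since $G$ has finite variation, (b) gives
$$
\la\E_ta_{\tau'}-a_t,e\ra=-\E_t\int_t^{\tau'}\!\!\int\la\nabla^2V\,e,\nabla g_u\ra\,d\nu\,du+\E_t\int_t^{\tau'}\phi(X_u)\,dG_u .
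$$
By Lemma~\ref{lem:taylor} with $z=e$, and because $\cB_u\le D^2$, the integral against $\nu$ is at most $C\lambda(\cB_u^{1/2}+D^2\cB_u^{2/3})$ in absolute value. By Jensen's inequality and Lemma~\ref{lem:mono}, the first term is then at most $C\sqrt{\lambda\Gamma_t}+CD^2\Gamma_t^{2/3}$ in absolute value.

For the second term, note that $\phi$ is centered and $1$-Lipschitz. So $\|\phi\|_{L^3(\nu)}\le C$ by the Poincar\'e inequality. By reversibility, the increments of $\phi(X_u)$ are half sums of increments of a forward and a backward martingale (the Lyons--Zheng decomposition). Their brackets grow at rate at most $2$. Hence $\E_t\sup_{t\le u\le t+8}|\phi(X_u)|^3\le C$. H\"older's inequality and $G_t-G_{\tau'}\le D^2$ bound the second term by $C(D\Gamma_t)^{2/3}$. Thus
\begin{equation}\label{eq:drift}
|\E_ta_{\tau'}-a_t|\le C\sqrt{\lambda\Gamma_t}+CD^2\Gamma_t^{2/3}.
\end{equation}

Next, $\PT8g_t=\E_tF_{t,8}$, so
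\begin{align*}
\ell(g_t)-\ell(\PT8g_t)={}&(\ell(g_t)-a_t)+\E_t\big[\ind_{\tau>t+8}\,(a_{t+8}-\ell(g_{t+8}))\big]+\E_t\,\ell(g_{t+8}-F_{t,8})\\
&+(a_t-\E_ta_{\tau'})+\E_t\big[\ind_{\tau\le t+8}\,(a_{\tau'}-\ell(g_{t+8}))\big].
\end{align*}
We bound the first two terms by \eqref{eq:al}, the third by \eqref{eq:ellP} and \eqref{eq:delta}, the fourth by \eqref{eq:drift}, and the last by $CD\pi_t$. This gives
$$
|\ell(g_t)-\ell(\PT8g_t)|\le R_t+CD^2(\Gamma_t+\pi_t)^{2/3},\qquad
\E\int_0^\tau R_t^2dt\le C\lambda\cG+C\eta^2D^4,
$$
with $R_t\ge0$. The left-hand side is also at most $C\eta D$, by \eqref{eq:ellP}. So the term after $R_t$ may be replaced by its minimum with $C\eta D$. The square of that minimum is at most $C\eta^{1/2}D^{7/2}(\Gamma_t+\pi_t)$, whose expected integral over $[0,\tau]$ is at most $C\eta^{1/2}D^6$. The triangle inequality in $L^2$ ends the proof.
\end{proof}

\section{Linear versus Lipschitz functions}\label{S4}

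We now restate Theorem~\ref{th:ic} in terms of the Laplace transform of $\mu$ alone. Let $\Lambda$ be the logarithmic Laplace transform of $\mu$ after centering, and set
$$
v_\mu(R)=\sup_{0<|\theta|\le R}\frac{\Lambda(\theta)}{|\theta|^2}.
$$
This function is non-decreasing, and $v_{\mu^m}=v_\mu$ for every $m$.

\begin{theorem}\label{th:lap}
Let $\mu$ be log-concave, $R>0$ and $p\ge2$. Assume that
\begin{equation}\label{eq:hyp}
R^2\sum_{0\le k\le\log_2p}v_\mu(2^{-k}R)\le p .
\end{equation}
Then every $cR$-Lipschitz function $f$ satisfies $\log\int e^fd\mu\le p+\int f\,d\mu$.
\end{theorem}

\begin{proof}
Assume first that $\mu$ is centered and uniformly log-concave, so that $V_1$ is uniformly convex. In this case we allow $2p$ in place of $p$ on the right of \eqref{eq:hyp}. Let $D=\sqrt p$ and $\eta=p^{-A}$, where $A\ge7$ is a universal integer such that $2^{3-A/2}\le c_1$. Then $\eta^{1/2}D^6\le c_1$. After a dilation we may assume that $R=KD$, for a large universal $K$. Take
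$$
j=\lceil22A\log_2p\rceil,\qquad t_k=2v_\mu(2^{-k}R)+2^{-k}/K .
$$
Then $4^{-j}\le\eta^{44}$ and $4^{-k}D/t_k\le2^{-k}R$. Since $v_\mu$ is monotone, $\sum_kt_k\le CA/K^2+1/K$, which is at most $c_0$ for large $K$. So $H(D,\eta)$ holds. For $\lambda R/K$-Lipschitz functions, Theorem~\ref{th:ic} gives
$$
\log\int e^fd\mu_1\le1+\frac{\lambda p}2+\int f\,d\mu_1\le p+\int f\,d\mu_1 .
$$
By \cite[Theorem 1.2]{KP}, a log-concave measure is the image of each of its Gaussian convolutions under a $1$-Lipschitz map. Hence the same inequality holds for $\mu$.

In general, consider the probability measures proportional to $e^{-\varepsilon|x|^2}\mu$. The domain of $\Lambda$ is open, so their centered logarithmic Laplace transforms converge to $\Lambda$ in $C^2$ on $\{|\theta|\le R\}$ as $\varepsilon\to0$. For small $\varepsilon$ they satisfy \eqref{eq:hyp} with $2p$. We conclude by Fatou's lemma.
\end{proof}

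A bound on $\sigma_p$ does not control $v_\mu$. It does so after a suitable change of measure.

\begin{theorem}\label{th:mom}
Inequality \eqref{eq:intro3} holds for every log-concave $\mu$, every $p\ge2$ and every $1$-Lipschitz $f$.
\end{theorem}

\begin{proof}
Center $\mu$ and let $R=cp/\sigma_p$. By Borell's lemma, $\sigma_k\le C(k/p)\sigma_p$ for $k\ge p$. Expanding the exponential, we see that $\Lambda(\theta)\le p$ for $|\theta|\le R$ if $c$ is small. Let $\theta_0$ maximize $\Lambda(\theta)-4p|\theta|^2/R^2$ on this ball. Comparison with $\theta=0$ gives $|\theta_0|\le R/2$. So the gradient vanishes at $\theta_0$, and maximality reads
$$
\Lambda(\theta_0+\theta)-\Lambda(\theta_0)-\la\nabla\Lambda(\theta_0),\theta\ra\le4p|\theta|^2/R^2,\qquad|\theta|\le R/2 .
$$
In other words, the log-concave measure $\tilde\mu=e^{\la\theta_0,x\ra-\Lambda(\theta_0)}\mu$ has $v_{\tilde\mu}(R/2)\le4p/R^2$. It therefore satisfies \eqref{eq:hyp} with $R$ replaced by $cR/\sqrt{\log p}$.

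Let $m=\int f\,d\tilde\mu$. Theorem~\ref{th:lap} gives $\int e^{\beta|f-m|}d\tilde\mu\le2e^p$, with $\beta=cR/\sqrt{\log p}$. By the Cauchy--Schwarz inequality,
$$
\Big(\int e^{\beta|f-m|/2}d\mu\Big)^2\le2e^p\,e^{\Lambda(\theta_0)+\Lambda(-\theta_0)}\le2e^{3p}.
$$
Hence $\|f-m\|_{L^p(\mu)}\le Cp/\beta$, and the theorem follows.
\end{proof}

\section{Isoperimetric profile for log-concave measures}\label{S5}

To pass from concentration to boundary measure, we use the following case of a theorem of E.~Milman.

\begin{theorem}[\cite{M10}]\label{th:mil}
Let $\mu$ be log-concave, $p\ge2$ and $\rho>0$. Assume that $\mu(A_\rho)\ge1-e^{-p}$ whenever $\mu(A)\ge1/2$. Then $I_\mu(t)\ge c\,t\log(1/t)/\rho$ for $e^{-p}\le t\le1/2$.
\end{theorem}

\begin{corollary}\label{cor:iso}
Let $0<t\le1/2$ and $p=\max(2,\log(1/t))$. If a log-concave measure $\mu$ satisfies \eqref{eq:hyp}, then $I_{\mu^\infty}(t)\ge cRt$.
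\end{corollary}

\begin{proof}
Each $\mu^m$ satisfies \eqref{eq:hyp}. Let $\mu^m(A)\ge1/2$ and $f=cR\,d(\cdot,A)$. Theorem~\ref{th:lap} applied to $-f$ gives $\int f\,d\mu^m\le p+\log2$. Applied to $f$, it then gives $\mu^m(f>4p)\le e^{-p}$. So Theorem~\ref{th:mil} applies with $\rho=4p/(cR)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:iso}
Let $h:(0,\infty)\to(0,\infty)$ satisfy \eqref{eq:h}, and set
$$
\tilde h(p)=\Big(\frac1p\int_0^p\frac{dq}{h(q)^2}\Big)^{-1/2}.
$$
Let $\mu$ be a log-concave measure on $\R^n$ such that $J_\mu(t)\ge t\,h(\log\frac1t)$ for $0<t\le1/2$. Then
$$
I_\mu(t)\ge I_{\mu^\infty}(t)\ge c\,t\,\tilde h\Big(\log\frac1t\Big),\qquad0<t\le\frac12 .
$$
In particular, if $h(q)/q^\vartheta$ is non-increasing for some $\vartheta<1/2$, then
$$
I_{\mu^\infty}(t)\ge c\sqrt{1-2\vartheta}\;t\,h\Big(\log\frac1t\Big).
$$
\end{theorem}

\begin{proof}
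Let $Z=\la x,\theta\ra$ with $|\theta|=1$, and let $z_0$ be its median under $\mu$. By assumption, the quantile of $Z$ at tail probability $e^{-s}$, $s\ge\log2$, moves with speed at most $1/h(s)$. This holds for both tails. By \eqref{eq:h}, $\int_0^s1/h\le2s/h(s)$. Therefore
\begin{equation}\label{eq:tail}
\mu\big(|Z-z_0|>2s/h(s)\big)\le2e^{-s},\qquad s>0 .
\end{equation}
Let $q\ge1$. By \eqref{eq:h} again, $s/h(s)\le(\sqrt{qs}+s)/h(q)$. So \eqref{eq:tail} is a tail bound of Bernstein type, and it implies (see \cite[Section 2.4]{BLM})
$$
v_\mu(c\,h(q))\le Cq/h(q)^2 .
$$
Fix $p\ge2$ and use this for $q_k=2^{-k}p$, $0\le k\le\log_2p$. We have $h(q_k)\ge2^{-k}h(p)\ge2^{-k}\tilde h(p)$. For $R\le c\,\tilde h(p)$ it follows that
$$
\sum_kv_\mu(2^{-k}R)\le C\sum_k\frac{q_k}{h(q_k)^2}\le C\int_0^p\frac{dq}{h(q)^2}=\frac{Cp}{\tilde h(p)^2}.
$$
Thus \eqref{eq:hyp} holds with $R=c\,\tilde h(p)$, unless $\tilde h$ vanishes, in which case there is nothing to prove. Since $\tilde h$ is non-decreasing, Corollary~\ref{cor:iso} gives the first claim. For the second, integrate the bound $h(q)^{-2}\le h(p)^{-2}(p/q)^{2\vartheta}$ over $q\le p$.
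\end{proof}

The choice $h(q)=q^{1-1/\alpha}$ gives \eqref{eq:intro1}. If half-spaces are tested in all the products, no assumption on the shape of the profile is needed.

\begin{theorem}\label{th:inf}
Inequality \eqref{eq:intro2} holds for every log-concave $\mu$ and every $t\in(0,1/2]$.
\end{theorem}

\begin{proof}
Center $\mu$. Let $t=e^{-q}$ and $h=J_{\mu^\infty}(t)/t$, which we may assume positive. Fix a unit vector $\theta$. Let $Z_m=m^{-1/2}\sum_{i\le m}\la x_i,\theta\ra$ under $\mu^m$, and define $z_m$ by $\PP(Z_m>z_m)=e^{-q}$. The tail of $Z_m$ is log-concave, and its logarithmic slope at $z_m$ is at most $-h$. So
$$
\PP(Z_m>z_m+s)\le e^{-q-hs},\qquad s\ge0 .
$$
By independence $\PP(Z_{4m}>2z_m)\ge e^{-4q}$, and hence $2z_m\le z_{4m}+3q/h$. The sequence $(z_m)$ is bounded by Chebyshev's inequality, so $\sup_mz_m\le3q/h$. It follows that
$$
m\,\Lambda\Big(\frac{h\theta}{2\sqrt m}\Big)=\log\E e^{hZ_m/2}\le3q
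$$
for every $m$. As $\Lambda$ is non-decreasing along rays, $v_\mu(h/2)\le24q/h^2$. With $p=\max(2,q)$, condition \eqref{eq:hyp} therefore holds for $R=ch/\sqrt{\log p}$. Corollary~\ref{cor:iso} completes the proof.
\end{proof}

\begin{remark}
The values of $h$ on $(0,\log2)$ play no role in the hypothesis of Theorem~\ref{th:iso}, so we may take $h$ constant there. Then $\tilde h(p)\ge c\,h(p)/\sqrt{\log(2+p)}$ for every $h$ in \eqref{eq:h}. The loss is unbounded only for profiles close to the Gaussian one. For products of measures on the line, \cite{BCR} shows that there is no such loss, and \cite{OAI} shows the same for $h(q)=\sqrt q$. We do not know whether it can always be removed.
\end{remark}

\section{Further examples}\label{S6}

We first answer the question of \cite{Biz}. Recall that $\|F\|_{\psi_\alpha}$ is the least $K$ such that $\int e^{|F/K|^\alpha}d\mu\le2$.

\begin{corollary}\label{cor:psi}
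Let $1\le\alpha<2$. Let $\mu$ be a centered log-concave measure with $\|\la\cdot,\theta\ra\|_{\psi_\alpha}\le1$ for all unit vectors $\theta$. Then every $1$-Lipschitz $f$ and every $t\in(0,1/2]$ satisfy
$$
\Big\|f-\int f\,d\mu\Big\|_{\psi_\alpha}\le\frac C{\sqrt{2-\alpha}},\qquad
I_{\mu^\infty}(t)\ge c\sqrt{2-\alpha}\;t\log^{1-\frac1\alpha}\frac1t .
$$
\end{corollary}

\begin{proof}
The tail bound \eqref{eq:tail} holds with $z_0=0$ and $h(s)=s^{1-1/\alpha}$. The rest of the proof of Theorem~\ref{th:iso} used nothing else. It gives the isoperimetric inequality, and it gives \eqref{eq:hyp} with $R=c\sqrt{2-\alpha}\,p^{1-1/\alpha}$. By Theorem~\ref{th:lap},
$$
\Big\|f-\int f\,d\mu\Big\|_{L^p(\mu)}\le\frac{Cp}R\le\frac{Cp^{1/\alpha}}{\sqrt{2-\alpha}}
$$
for all $p\ge2$. This is equivalent to the $\psi_\alpha$ bound.
\end{proof}

\begin{example}
Let $\nu_\alpha$ have density proportional to $e^{-|x|^\alpha}$ on the line, with $1\le\alpha<2$. Let $\mu=e^{-U}\nu_\alpha^n$ be a probability measure, where $U$ is any even convex function. Eskenazis, Nayar and Tkocz \cite{ENT} proved that $\nu_\alpha^n(K\cap L)\ge\nu_\alpha^n(K)\nu_\alpha^n(L)$ for symmetric convex sets $K$ and $L$. Apply this to a slab and to the sublevel sets of $U$. It shows that linear functions have lighter tails under $\mu$ than under $\nu_\alpha^n$. Under $\nu_\alpha^n$, the $\psi_\alpha$ norms of unit linear functions are bounded by $C$, by \cite{BCR0}. Corollary~\ref{cor:psi} gives
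$$
I_\mu(t)\ge c\sqrt{2-\alpha}\;t\log^{1-\frac1\alpha}\frac1t ,
$$
uniformly in $n$ and $U$. So the isoperimetric inequality of Barthe, Cattiaux and Roberto for $\nu_\alpha^n$ survives all even log-concave perturbations.
\end{example}

\end{document}
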